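\documentclass[12pt]{article}

\usepackage[width=17.5cm,height=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MU}{\mathsf{MU}}
\newcommand{\HZ}{\mathsf{H}\Z}
\newcommand{\E}{\mathsf{E}}
\newcommand{\B}{\mathsf{A}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\RG}{R\Gamma}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Top}{\mathrm{Top}}
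\newcommand{\et}{\textup{\'et}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The stable homotopy groups of motivic spheres over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homotopy groups of the motivic sphere spectrum over a ring of $S$-integers are shown to be finitely generated in every bidegree. Over $\Z$, the main result expresses all of them, at every prime, through the real and complex motivic stems and one \'etale cohomology group, which vanishes at regular primes. In weight zero the answer is purely topological: for $s\geq 1$, the $s$-th group is $\pi_s^\Top\oplus\pi_s^\Top(\RR P^\infty_+)\oplus\pi_{s+1}^\Top$.
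\end{abstract}

\section{Introduction}

The homotopy groups of the motivic sphere spectrum $\unit_\Z$ act on every motivic spectrum over every scheme. They are arranged in Milnor-Witt stems $\pi_{s+(\star)}$, each graded by the weight. Over a field, Morel identified the zeroth stem with Milnor-Witt $K$-theory \cite{morel}. R\"ondigs recently did the same over $\Z$, and drew attention to the finite generation of the resulting groups \cite{roendigs}. The present article treats all stems at once. Its first result is an arithmetic version of Serre's finiteness theorem.

\begin{theorem}\label{thm:A}
Let $R$ be a ring of $S$-integers in a number field. Then $\pi_{s+(w)}\unit_R$ is finitely generated for all $s,w\in\Z$.
\end{theorem}

Over $\Z$ the groups are therefore determined by their completions at all primes, which the main result describes. For a ring $B$, let $\Gamma_w(B)$ be the spectrum whose homotopy groups are those of $\unit_B$ in weight $w$.

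\begin{theorem}\label{thm:B}
Let $p$ be a prime and $w\in\Z$. If $p$ is odd, write
\[ H^2_\et\bigl(\Z[1/p],\Z_p(-w)\bigr)\cong\Z_p/d_1\oplus\dots\oplus\Z_p/d_e \]
with $d_i\in p\Z_p$, possibly zero. If $p=2$, set $e=0$. After $p$-completion there is a fiber sequence
\[ \Sigma^{-1}\Gamma_{w+2}(\CC)\vee\bigvee_{i=1}^e\Sigma^{-2}\Gamma_{w+2}(\CC)/d_i\longrightarrow\Gamma_w(\Z)\longrightarrow\Gamma_w(\RR). \]
\end{theorem}

If $p$ is regular, and in particular if $p=2$, then $e=0$ in all weights. The $p$-completed stems then form a long exact sequence
\[ \dotsb\to\pi_{s-1+(w+2)}\unit_\CC\to\pi_{s+(w)}\unit_\Z\to\pi_{s+(w)}\unit_\RR\xrightarrow{\partial}\pi_{s-2+(w+2)}\unit_\CC\to\dotsb \]
whose other terms have been computed in a large range \cite{belmont-isaksen,iwx}. For odd $p$, Corollary~\ref{cor:odd} identifies $\Gamma_w(\Z)$ outright. For $p=2$, Proposition~\ref{prop:boundary} determines $\tau^2\partial$. This determines $\partial$ on homotopy groups in weights $w\leq0$. In positive weights $\partial$ is obtained only modulo $\tau^2$-torsion, and the $2$-primary extension problems are not solved in general. Theorem~\ref{thm:number-rings} is a version of Theorem~\ref{thm:B} for all rings of $S$-integers.

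In weight zero, the motivic stems over $\CC$ are the topological ones by a theorem of Levine \cite{levine.comparison}, and those over $\RR$ are the $C_2$-equivariant ones by a theorem of Heller and Ormsby \cite{heller-ormsby}. The integral counterpart needs no completion.

\begin{theorem}\label{thm:C}
The endomorphism spectrum of $\unit_\Z$ is
\[ \Gamma_0(\Z)\simeq\Sph\vee\Sigma^\infty\RR P^\infty_+\vee\Sigma^{-1}\tau_{\geq2}\Sph. \]
\end{theorem}

The first few groups look as follows.
\[
\begin{array}{c|ccccccc}
s&0&1&2&3&4&5&6\\ \hline
\pi_{s+(0)}\unit_\Z&\Z^2&(\Z/2)^4&(\Z/2)^3\oplus\Z/24&(\Z/24)^2\oplus\Z/8&\Z/2&\Z/2&(\Z/2)^3\oplus\Z/240
\end{array}
\]

Theorem~\ref{thm:B} is modelled on the descriptions of $K(\Z)$ by B\"okstedt, Dwyer-Friedlander and Dwyer-Mitchell \cite{boekstedt,dwyer-friedlander,dwyer-mitchell}. The closest earlier result for spheres is due to Bachmann and {\O}stv{\ae}r \cite{bachmann-ostvaer}. They describe the $2$-complete stems over $2$-regular number rings in which $2$ is inverted, by means of $\RR$, $\CC$ and a finite field. For the stems over fields, and their relation to Galois cohomology, see \cite{wilson-ostvaer,beo,bbx}. Residue characteristic $p$ is accessible thanks to the Hopkins-Morel equivalence at the characteristic, recently proved by Bachmann and Hopkins \cite{bachmann-hopkins}.

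The proof resolves the sphere by algebraic cobordism and compares the resolution with its \'etale realization. There are two main points. First, the resolution sees only the $\eta$-completion. Section~\ref{sec:finite} shows that this loses nothing $2$-adically over a number ring, even if $2$ is not invertible. Second, the fundamental group of $\Z[1/p]$ acts nontrivially on every term of the resolution, but trivially on the resulting filtration of the sphere (Proposition~\ref{prop:constant}). This separates the topology from the arithmetic. The computations of \cite{roendigs} are not used, and its description of the zeroth stem over $\Z$ is recovered in Remark~\ref{rem:zero}.

\subsubsection*{Notation}

As in \cite{roendigs}, $S^{s+(w)}=S^{s+w,w}$ and $\pi_{s+(w)}=\pi_{s+w,w}$. For $\E\in\SH(\Z)$ and a ring $B$, let $\Gamma_w(B,\E)$ be the spectrum of maps from $S^{0,w}$ to $\E_B$. Thus $\pi_a\Gamma_w(B,\E)=\pi_{a,w}\E_B$ and $\Gamma_w(B)=\Gamma_w(B,\unit)$. Spitzweck's spectrum $\HZ$ \cite{spitzweck.hz} gives the motivic complexes $\Z(n)(B)=\Gamma_{-n}(B,\HZ)$. The Hopf map $\eta\in\pi_{1,1}\unit$ and $\rho=[-1]\in\pi_{-1,-1}\unit$ satisfy $\eta(2+\eta\rho)=0$. The $\eta$-completion $\unit^\wedge_\eta$ is always formed over the base in question.

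A motivic spectrum is $k$-connective if it is built under colimits and extensions from the $\Sigma^{s+(w)}Y_+$ with $Y$ smooth and $s\geq k$. Over a base of dimension at most one, its homotopy sheaves then vanish in stems $s<k-1$ \cite{druzhinin}. This will be called the connectivity theorem.

The topological sphere spectrum is $\Sph$, with homotopy groups $\pi_s^\Top$. Set
\[ \fil^q=\Tot\tau_{\geq2q}\MU^{\wedge\bullet+1},\qquad\gr^q=\fil^q/\fil^{q+1}. \]
The spectrum $\fil^q$ is $q$-connective and of finite type, and equals $\Sph$ for $q\leq0$. The layer $\gr^q$ is a perfect complex of abelian groups with $\pi_a\gr^q=\Ext^{2q-a,2q}_{\MU_*\MU}(\MU_*,\MU_*)$. After $p$-completion, $\fil^q\simeq\Gamma_q(\CC)$, and $\fil^{q+1}\to\fil^q$ is multiplication with $\tau$ \cite{levine.anss,gikr}.

Throughout, $R$ is a ring of $S$-integers in a number field $F$ with $r_1$ real places, $p$ is a prime, and $X=\Spec R[1/p]$. Moreover, $V$ is a set of real places of $F$, which must contain all of them if $p=2$. A subscript $V$ denotes the fiber of restriction to these places. For instance, $\RG_V(X,\cF)$ is the fiber of $\RG_\et(X,\cF)\to\prod_V\RG_\et(\RR,\cF)$, with cohomology groups $H^i_V(X,\cF)$.

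\section{Cohomology of number rings}

The following consequence of Poitou-Tate duality is the basic arithmetic input; see \cite[Theorem I.4.10 and Section II.2]{milne}.

\begin{lemma}\label{lem:pt}
Let $\cF$ be a locally constant sheaf of finite abelian $p$-groups on $X$. Then $H^i_V(X,\cF)$ is finite, and zero unless $0\leq i\leq2$.
\end{lemma}

The complex $\Z(n)(R)$ vanishes for $n<0$. It equals $\Z$ for $n=0$, and for $n=1$ its cohomology consists of $R^\times$ in degree $1$ and $\mathrm{Pic}(R)$ in degree $2$. All groups $H^i(R,\Z(n))$ are finitely generated, by Quillen's finiteness theorem and the norm residue theorem \cite{kahn}.

\begin{lemma}\label{lem:bl}
For $n\geq2$, the comparison map $\Z/p(n)_V(R)\to\RG_V(X,\mu_p^{\otimes n})$ is an equivalence.
\end{lemma}

\begin{proof}
The complex $\Z/p(n-1)$ vanishes on finite fields of characteristic $p$ \cite{geisser-levine}. By localization, $R$ may be replaced with $R[1/p]$. On $X$ one has $\Z/p(n)\simeq\tau_{\leq n}R\epsilon_*\mu_p^{\otimes n}$, where $\epsilon$ is the projection from the \'etale to the Zariski site \cite[Theorem 1.2]{geisser}. Apply Lemma~\ref{lem:pt} to the nonempty open subsets of $X$. It shows that $R^i\epsilon_*\mu_p^{\otimes n}$ is the constant sheaf $\prod_VH^i_\et(\RR,\mu_p^{\otimes n})$ for $i\geq3$. Constant Zariski sheaves on $X$ have no higher cohomology. Hence the comparison maps for $X$ and for $\prod_V\RR$ have the same cofiber.
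\end{proof}

\begin{lemma}\label{lem:rho}
Let $w$ be an integer.
\begin{enumerate}
\item The spectrum $\Gamma_w(R,\HZ/\rho)$ is $(-3)$-connective, with finitely generated homotopy groups.
\item Let $L$ be a field of characteristic not $2$ such that $L(\sqrt{-1})$ has $2$-cohomological dimension at most $d+2$. Then $\Gamma_w(L,\HZ/(2,\rho))$ is $(-d-3)$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ consist of all real places. For $i\geq3$ and all $n$, restriction identifies $H^i(R,\Z/p(n))$ with $\prod_VH^i(\RR,\Z/p(n))$. Indeed, both vanish for $n\leq1$, and Lemmas~\ref{lem:pt} and~\ref{lem:bl} apply for $n\geq2$. Multiplication with $\rho$ is bijective on these groups over $\RR$. So $\Gamma_w(R,\HZ/\rho)/p$ is $(-3)$-connective for every $p$, and finite generation gives (1).

For (2), the group $H^i(L,\Z/2(n))$ is Galois cohomology if $i\leq n$, and zero otherwise. The exact sequence of the extension $L(\sqrt{-1})/L$ shows that $\rho$ acts bijectively on Galois cohomology from degree $d+3$ on.
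\end{proof}

\section{Algebraic cobordism}

Let $\f_q$ and $\s_q$ denote effective covers and slices. They are formed over $\Z$, and the results are pulled back to other bases.

\begin{theorem}[Bachmann-Hopkins, Spitzweck]\label{thm:hm}
In $\SH(\Z)$ one has $\s_q\MGL\simeq\Sigma^{2q,q}\HZ\otimes\pi_{2q}\MU$. The cover $\f_q\MGL$ is built under colimits from the $\Sigma^{2j,j}\MGL$ with $j\geq q$.
\end{theorem}

\begin{proof}
Spitzweck \cite{spitzweck.slices} deduces both statements from the Hopkins-Morel equivalence, which holds over $\Z$ by \cite[Theorem 7.2]{bachmann-hopkins}.
\end{proof}

Let $\B^\bullet=\MGL^{\wedge\bullet+1}$. Each $\B^m$ is a sum of spectra $\Sigma^{2j,j}\MGL$ with $j\geq0$, finitely many for each $j$. In its normalization $\MGL\wedge(\MGL/\unit)^{\wedge m}$, only $j\geq m$ occurs. By Theorem~\ref{thm:hm}, $\f_q\B^m$ is $q$-connective. The connectivity theorem thus gives
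\begin{equation}\label{eq:complete}
\lim_q\Gamma_w(B,\f_q\B^m)\simeq0
\end{equation}
for every Dedekind domain or field $B$. Maps between finite sums of copies of $\HZ=\s_0\unit$ form discrete spaces and are detected by Betti realization. As in \cite{levine.comparison}, this identifies $\s_q\B^\bullet$ with $\Sigma^{2q,q}\HZ\otimes\pi_{2q}\MU^{\wedge\bullet+1}$ as a cosimplicial object. Consequently
\begin{equation}\label{eq:layer}
\Tot\Gamma_w(B,\s_q\B^\bullet)\simeq\gr^q\otimes_\Z\Z(q-w)(B).
\end{equation}

The next lemma is known \cite{mantovani,bachmann-ostvaer}. Its proof is included for convenience.

\begin{lemma}\label{lem:tot}
Over a Dedekind domain or a field, $\unit^\wedge_\eta\simeq\Tot\B^\bullet$.
\end{lemma}

\begin{proof}
Since $\eta$ is zero on each $\B^m$, the totalization is $\eta$-complete. It remains to check the claim modulo $\eta$. Let $I$ be the fiber of $\unit\to\MGL$, which is connective. The fiber of $\E\to\Tot(\E\wedge\B^\bullet)$ is $\Lambda(\E)=\lim_n\E\wedge I^{\wedge n}$, and $\Lambda$ vanishes on $\MGL$-modules. One has $\MGL_{\leq0}\simeq(\unit/\eta)_{\leq0}$ \cite[Theorem 3.8]{hoyois.mgl}. So every object of the heart of the homotopy $t$-structure on which $\eta$ is zero is an $\MGL$-module. Each homotopy object of $\unit/\eta$ is an extension of two such objects. Hence $\Lambda(\unit/\eta)\simeq\Lambda((\unit/\eta)_{\geq k})$ for all $k$, and this vanishes by the connectivity theorem.
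\end{proof}

\begin{corollary}\label{cor:transfer}
Let $B$ be a Dedekind domain or a field, and let $\E$ be $\unit/\rho$ or $\unit/(2,\rho)$. Suppose that $\Gamma_v(B,\HZ\wedge\E)$ is $c$-connective for all $v$. Then so is $\Gamma_w(B,\unit^\wedge_\eta\wedge\E)$ for all $w$. If the former spectra also have finitely generated homotopy groups, then so do the latter.
\end{corollary}

\begin{proof}
Filter $\Tot\Gamma_w(B,\B^\bullet\wedge\E)$ by the cosimplicial degree $m$, and then by the slice degree $j\geq m$. The filtration is complete by~\eqref{eq:complete}. The layer at $(m,j)$ is a finite sum of copies of $\Sigma^{2j-m}\Gamma_{w-j}(B,\HZ\wedge\E)$, and is therefore $(j+c)$-connective. In particular only finitely many layers contribute to each homotopy group.
\end{proof}

\section{Connectivity and finite generation}\label{sec:finite}

Removing the $\eta$-completion requires a vanishing line, which has to be carried from the generic point of $\Spec R$ to its closed points. Let $\OO$ be the localization of $R$ at a maximal ideal, with uniformizer $\varpi$ and residue field $k$. Let $i$ and $j$ be the inclusions of the closed and the generic point of $\Spec\OO$. The two lemmas below adapt techniques of Gabber, Schmidt-Strunk \cite{schmidt-strunk} and Druzhinin-Kolderup-{\O}stv{\ae}r \cite{dko}.

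\begin{lemma}\label{lem:jstar}
Let $M$ be a strictly $\A^1$-invariant sheaf over $F$, and let $U$ be the henselization of a smooth $\OO$-scheme $Y$ at a point $y$. Then $H^q_{\mathrm{Nis}}(U_F,M)=0$ for $q>0$.
\end{lemma}

\begin{proof}
Only points of the special fiber need attention. A class $\alpha\in H^q(U_F,M)$ vanishes at the generic point of $U$. Replace $Y$ with a connected affine \'etale neighborhood of $y$ whose special fiber is irreducible. Then $\alpha$ may be assumed to be defined on $Y_F$, and to vanish outside the zero locus of a function $\phi$ on $Y$. After dividing by a power of $\varpi$, the function $\phi$ is nonzero on $Y_k$. One may assume $\phi(y)=0$.

Since $k$ is perfect, there are \'etale coordinates $x_1,\dotsc,x_{d-1},t$ at $y$ such that $\{\phi=0\}$ is quasi-finite at $y$ over $\A^{d-1}_\OO$. To obtain them, lift a separating transcendence basis of $k(y)$ and a regular system of parameters of $\OO_{Y_k,y}$ ending in $t$. By prime avoidance, the parameters can be chosen so that replacing $t$ with $\phi$ again gives a system of parameters.

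Put $C=U\times_{\A^{d-1}}Y$. It has a diagonal section $\Delta$ and an \'etale map $t\colon C\to\A^1_U$. As $U$ is henselian, $C$ can be shrunk around $\Delta$ so that the zero locus $Z\subset C$ of $\phi$ is local and finite over $U$. The closed point of $Z$ lies on $\Delta$, so $t$ embeds $Z$ as a closed subscheme by Nakayama's lemma. After shrinking again, $t^{-1}(t(Z))=Z$. By excision, the pullback of $\alpha$ to $C_F$ comes from a class on $\PP^1\times U_F$ supported on $Z_F$. This class restricts to $\alpha$ along the section $t\circ\Delta$, and to zero along the $\A^1$-homotopic section $\infty$.
\end{proof}

For a smooth affine $\OO$-scheme $Y$, let $Y^h$ be its henselization along the special fiber.

\begin{lemma}\label{lem:istar}
Let $G$ be an additive presheaf of spectra with framed transfers on smooth $\OO$-schemes, and let $i^*G$ be its pullback as a motivic $S^1$-spectrum. For $Y=\Gm^r$, there is a natural equivalence
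\[ (i^*G)(Y_k)\simeq\bigl|G\bigl((Y\times\Delta^\bullet)^h\bigr)\bigr|. \]
\end{lemma}

\begin{proof}
Replacing $G$ with the left Kan extension of its restriction to affine schemes changes neither side. Let $G_k$ be the pullback of $G$ as a presheaf with framed transfers. Its motivic localization is $i^*G$ \cite[Lemma 16]{hoyois.loc}. Over a perfect field, motivic localization of such presheaves is given by $L_{\mathrm{Nis}}L_{\A^1}$ and commutes with $\Gm$-loops \cite[Theorem 3.4.11 and the proof of Theorem 3.5.8]{ehksy}. Hence $(i^*G)(Y_k)\simeq|G_k(Y_k\times\Delta^\bullet)|$. Restriction to special fibers defines a map
\begin{equation}\label{eq:restr}
\bigl|G\bigl((Y\times\Delta^\bullet)^h\bigr)\bigr|\longrightarrow|G_k(Y_k\times\Delta^\bullet)|.
\end{equation}

Both sides of~\eqref{eq:restr} preserve colimits in $G$. So it suffices to treat the presheaf of framed correspondences to a smooth affine scheme, before group completion. On affine schemes, and compatibly with base change, that presheaf is $L_{\A^1}$-equivalent to a filtered colimit of smooth quasi-projective $\OO$-schemes \cite[Corollary 2.3.27 and Theorem 5.1.5]{ehksy}. Both sides of~\eqref{eq:restr} take $\A^1$-homotopic maps to homotopic maps, and hence invert $L_{\A^1}$-equivalences.

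It remains to see that $H((Y\times\Delta^\bullet)^h)\to H(Y_k\times\Delta^\bullet)$ is a trivial Kan fibration if $H$ is smooth and quasi-projective. A lifting problem in degree $m$ is a map to $H$ from the union of the special fiber and the faces of $(Y\times\Delta^m)^h$. This union is cut out by $\varpi t_0\dotsm t_m$, and $(Y\times\Delta^m)^h$ is henselian along it. By Jouanolou's device $H$ may be taken affine, and then the map extends by smoothness \cite{elkik}.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $\E=\unit/(2,\rho)$. Then $\pi_{a,w}\E_R=0$ for $a<-4$ and all $w$.
\end{proposition}

\begin{proof}
Let $L$ be finitely generated of transcendence degree $d$ over $F$. The map $\unit_L/2\to(\unit_L)^\wedge_\eta/2$ is an isomorphism on homotopy groups \cite[Theorem 1]{hko}. Lemma~\ref{lem:rho} and Corollary~\ref{cor:transfer} yield
\begin{equation}\label{eq:field}
\pi_{a,w}\E_L=0\quad\text{for }a<-d-3.
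\end{equation}
The same holds with $d=0$ if $L$ is finite. In odd characteristic, use \cite[Theorem 4]{levine.convergence} and \cite[Theorem 3.50]{rso} in place of \cite{hko}. In characteristic $2$, the $2$-complete stems of $L$ are given by the Adams-Novikov $E_2$-term \cite[Section 1.2]{bachmann-hopkins}, and so they vanish for $a<0$.

The main step is the claim that $\pi_{a,w}(i^*j_*\E_F)=0$ for $a<-3$. Let $M$ be the $t$-th homotopy module of $\E_F$, with component sheaves $M_n=\underline{\pi}_{t-(n)}\E_F$. By~\eqref{eq:field} and unramifiedness, $M_n$ vanishes on smooth $F$-schemes of dimension less than $n-t-3$. By Lemma~\ref{lem:jstar}, the $n$-th level of $j_*M$ is the Nisnevich localization of the presheaf of abelian groups $G_n\colon Y\mapsto M_n(Y_F)$. It has framed transfers, as do the levels of every motivic spectrum \cite[Theorem 18]{hoyois.loc}. Now
\[ \pi_{u-(m)}(i^*j_*M)=\colim_n\pi_u\bigl(\Omega_{\Gm}^{n-m}i^*G_n\bigr)(k). \]
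By Lemma~\ref{lem:istar}, the $n$-th term is a summand of $\pi_u|G_n((\Gm^{n-m}\times\Delta^\bullet)^h)|$. This simplicial abelian group is zero in degrees less than $m-t-3$. Thus $\pi_{s-(m)}(i^*j_*\Sigma^tM)=0$ if $s-m<-3$. Lemma~\ref{lem:jstar} and Morel's connectivity theorem over $k$ also show that $i^*j_*$ preserves connectivity. So only finitely many $t$ contribute to each stem of $i^*j_*\E_F$, and the claim follows.

The fiber sequence $i^!\E_\OO\to\E_k\to i^*j_*\E_F$ now gives $\pi_{a,w}i^!\E_\OO=0$ for $a<-4$. The localization sequence
\[ \bigoplus_\OO\pi_{a,w}i^!\E_\OO\to\pi_{a,w}\E_R\to\pi_{a,w}\E_F \]
concludes the proof.
\end{proof}

\begin{proposition}\label{prop:eta}
Over $R$, the maps $\unit/2\to\unit^\wedge_\eta/2$ and $\unit/\rho\to\unit^\wedge_\eta/\rho$ are isomorphisms on homotopy groups. If $p$ is odd, then
\[ \Gamma_w(R)^\wedge_p\simeq\Gamma_w(R,\unit^\wedge_\eta)^\wedge_p\vee\bigvee_{r_1}\Sigma^w\Sph^\wedge_p. \]
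The same holds over $\RR$, with $r_1=1$, compatibly with restriction to the real places.
\end{proposition}

\begin{proof}
The fiber $\N$ of $\unit\to\unit^\wedge_\eta$ is the limit of the $\Sigma^{n,n}\unit$ along $\eta$. Proposition~\ref{prop:vanishing} shows $\pi_{*,*}\N/(2,\rho)=0$. Since $\eta$ is invertible on $\N$, one has $\eta\rho=-2$ on $\pi_{*,*}\N$ and on $\pi_{*,*}\N/2$. So $2$ acts bijectively on $\pi_{*,*}\N/2$, which is therefore zero. Then $2$ acts bijectively on $\pi_{*,*}\N$, and so does $\rho$. Over $\RR$, the vanishing of $\pi_{*,*}\N/2$ is \cite[Theorem 1]{hko}.

After inverting $2$, the sphere splits into a summand on which $\eta$ is zero and the summand $\unit[1/2,\rho^{-1}]$, on which $\eta$ is invertible. Bachmann identifies $\SH[\rho^{-1}]$ with sheaves of spectra on the real spectrum \cite{bachmann.real}. For $R$, this is the finite set of real places. Hence
\begin{equation}\label{eq:real}
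\Gamma_w(R,\unit[\rho^{-1}])\simeq\bigvee_{r_1}\Sigma^w\Sph,
\end{equation}
and similarly for $\RR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:eta}, Lemma~\ref{lem:rho} and Corollary~\ref{cor:transfer}, the groups $\pi_{a,w}\unit_R/\rho$ are finitely generated, and zero for $a<-3$. Hence in the sequence
\[ \pi_{s+(w)}\unit_R\xrightarrow{\rho}\pi_{s+(w-1)}\unit_R\xrightarrow{\rho}\pi_{s+(w-2)}\unit_R\xrightarrow{\rho}\dotsb \]
every map has finitely generated kernel and cokernel, and almost all maps are isomorphisms. The colimit is $(\pi_s^\Top)^{r_1}$ by~\eqref{eq:real}. It is finitely generated by Serre's theorem, and then so is every term.
\end{proof}

\section{\'Etale realization}

Let $Y$ be $X$, $\Spec\RR$ or $\Spec\CC$, and let $\cT(Y)$ be the category of $p$-complete hypercomplete \'etale sheaves of spectra on $Y$. \'Etale locally, $Y$ has finite $p$-cohomological dimension, so hypercomplete sheaves are the limits of their Postnikov towers. Bachmann's rigidity theorem \cite{bachmann.rigidity} identifies $\cT(Y)$ with the $p$-completed \'etale localization of $\SH(Y)$. This gives a symmetric monoidal, colimit preserving functor $\Rea\colon\SH(Y)\to\cT(Y)$ which commutes with base change. Over $\CC$ it is the $p$-completed Betti realization, because the latter satisfies \'etale descent.

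The invertible object $\Sph(n)=\Rea S^{0,n}$ has stalks $\Sph^\wedge_p$ and homology $\Z_p(n)$. There are natural maps
\begin{equation}\label{eq:real-map}
\Gamma_w(Y,\E)\to\RG\bigl(Y,\Sph(-w)\wedge\Rea\E\bigr).
\end{equation}
One has $\Rea\HZ\simeq\Z_p$, and for $\E=\HZ$ the map~\eqref{eq:real-map} is the comparison from motivic to \'etale cohomology \cite[Theorem 1.2]{geisser}.

Call $\cF\in\cT(X)$ \emph{$k$-connective} if $\cF/p$ is so. Call it \emph{lisse} if $\cF/p$ is bounded below and has locally constant homotopy sheaves with finite stalks. For a $k$-connective lisse $\cF$, Lemma~\ref{lem:pt} shows that $\RG_V(X,\cF)$ is $(k-2)$-connective.

Let $c(T)\in\cT(X)$ be the constant sheaf on a spectrum $T$. If $T$ is bounded below and of finite type, its Postnikov tower exhibits $\Sph(n)\wedge c(T)$ as a limit of finite extensions of shifts of the sheaves $\pi_kT\otimes\Z_p(n)$. In particular this sheaf is lisse. Set
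\[ \M_V(n)=\RG_V(X,\Sph(n)). \]

\begin{lemma}\label{lem:moore}
If $T$ is bounded below and of finite type, then $\M_V(n)\wedge T\to\RG_V(X,\Sph(n)\wedge c(T))$ is a $p$-adic equivalence. The spectrum $\M_V(n)$ is built from finitely many $p$-complete spheres of dimensions $0,-1,-2$, and has homology $H^{-*}_V(X,\Z_p(n))$.
\end{lemma}

\begin{proof}
The map is an equivalence for finite $T$. If $T$ is $k$-connective, both sides are $(k-2)$-connective. Approximation by skeleta proves the first statement. For the second, take for $T$ the Eilenberg-MacLane spectrum of $\Z$ and use Lemma~\ref{lem:pt}.
\end{proof}

The sheaf $\Rea\MGL$ is a twisted form of $\MU$, with homotopy sheaves $\pi_{2j}\MU\otimes\Z_p(j)$. The twist disappears after totalization. The reason is that the filtration $\fil^q$ does not depend on the chosen cover of $\Sph$, an idea familiar from the even filtration \cite{hrw}.

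\begin{proposition}\label{prop:constant}
The sheaf $\Rea\f_q\B^m$ is lisse and $2q$-connective. There is an equivalence
\[ \Tot\Rea\f_q\B^\bullet\simeq c(\fil^q) \]
in $\cT(X)$ which is natural in $q$. The totalization commutes with pullback to $\RR$ and $\CC$.
\end{proposition}

\begin{proof}
The sheaf $\Rea\MGL$ is connective, since $\MGL$ is built from spheres $S^{2j,j}$ with $j\geq0$. By Theorem~\ref{thm:hm}, $\Rea\f_q\B^m$ is $2q$-connective, and $(\Rea\s_j\B^m)/p^n$ is a finite sum of copies of $\Sigma^{2j}\mu_{p^n}^{\otimes j}$. This proves the first statement, and also
\[ (\Rea\f_q\B^m)/p^n\simeq\tau_{\geq2q}\bigl((\Rea\MGL)^{\wedge m+1}/p^n\bigr). \]
For a commutative algebra $\cB$ in $\cT(X)$, define
\[ T^q_n(\cB)=\Tot\tau_{\geq2q}\bigl(\cB^{\wedge\bullet+1}/p^n\bigr). \]
Consider $\cB_1=c(\MU)$, $\cB_2=\Rea\MGL$ and $\cB_1\wedge\cB_2$. In each case the cofiber of the unit is $2$-connective, so the $m$-th layer of the totalization tower is $m$-connective. These three totalizations are therefore lisse and commute with pullback. Moreover, $T^q_n(\cB_1)\simeq c(\fil^q)/p^n$ and $T^q_n(\cB_2)\simeq(\Tot\Rea\f_q\B^\bullet)/p^n$. The maps
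\[ T^q_n(\cB_1)\longrightarrow T^q_n(\cB_1\wedge\cB_2)\longleftarrow T^q_n(\cB_2) \]
are natural in $q$ and $n$. It suffices to show that they are equivalences, and to pass to the limit over $n$.

Since $X$ is connected, this can be checked at a complex point. There the two maps are induced by the two inclusions $\MU\to\MU\wedge\MU$. Multiplication is an algebra map in the other direction. Any two maps between commutative algebras induce cosimplicially homotopic maps of Amitsur complexes. So both inclusions induce cosimplicial homotopy equivalences. These are preserved by $\tau_{\geq2q}(-/p^n)$ and inverted by $\Tot$.
\end{proof}

\begin{proposition}\label{prop:descent}
For $q\geq w+2$, \'etale realization induces a $p$-adic equivalence
\[ \Tot\Gamma_w(R,\f_q\B^\bullet)_V\simeq\M_V(-w)\wedge\fil^q. \]
\end{proposition}

\begin{proof}
Restriction to $X$ and~\eqref{eq:real-map} give maps
\[ \bigl(\Gamma_w(R,\f_q\B^m)_V\bigr)^\wedge_p\to\RG_V\bigl(X,\Sph(-w)\wedge\Rea\f_q\B^m\bigr). \]
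Both sides have vanishing limit as $q\to\infty$: the source by~\eqref{eq:complete}, and the target because it is $(2q-2)$-connective. On the $j$-th slice, the map is modulo $p$ a sum of shifts of the comparison map in weight $j-w$. For $j\geq w+2$ this is an equivalence by Lemma~\ref{lem:bl}. Hence the displayed map is an equivalence for $q\geq w+2$. Now totalize, and apply Proposition~\ref{prop:constant} and Lemma~\ref{lem:moore}.
\end{proof}

\section{The sphere spectrum}

In this section all spectra are $p$-completed, unless stated otherwise. Let $\Phi_w$ be the fiber of
\[ \Gamma_w(R,\unit^\wedge_\eta)\to\prod_V\Gamma_w(\RR,\unit^\wedge_\eta). \]
If $V$ consists of all real places, Proposition~\ref{prop:eta} shows that omitting both $\eta$-completions does not change $\Phi_w$.

\begin{theorem}\label{thm:number-rings}
There is a filtration $\Phi_w^2\to\Phi_w^1\to\Phi_w^0=\Phi_w$ with
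\[ \Phi^0_w/\Phi^1_w\simeq\gr^w\otimes_\Z\Z(0)_V(R),\qquad
\Phi^1_w/\Phi^2_w\simeq\gr^{w+1}\otimes_\Z\Z(1)_V(R),\qquad
\Phi^2_w\simeq\M_V(-w)\wedge\fil^{w+2}. \]
\end{theorem}

\begin{proof}
Set $\Phi^j_w=\Tot\Gamma_w(R,\f_{w+j}\B^\bullet)_V$. Slices below the $w$-th do not contribute in weight $w$, so $\Phi^0_w\simeq\Phi_w$ by Lemma~\ref{lem:tot}. The two quotients are given by~\eqref{eq:layer}, and $\Phi^2_w$ by Proposition~\ref{prop:descent}.
\end{proof}

Thus the units and the class group of $R$ meet only one row of the Adams-Novikov $E_2$-term in each weight. All remaining arithmetic is contained in the finite spectrum $\M_V(-w)$.

From now on $R=\Z$. For $V=\{\infty\}$, the complex $\Z(0)_V(\Z)$ is zero. So is the $p$-completion of $\Z(1)_V(\Z)$, because $\mathrm{Pic}(\Z)=0$ and $\RR^\times/\Z^\times$ is uniquely divisible. Theorem~\ref{thm:number-rings} therefore becomes a fiber sequence
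\begin{equation}\label{eq:main}
\M_V(-w)\wedge\fil^{w+2}\longrightarrow\Gamma_w(\Z)\longrightarrow\Gamma_w(\RR).
\end{equation}

\begin{proposition}\label{prop:boundary}
Suppose that $p-1$ divides $w$, which is no condition for $p=2$. Let $\ell=3$ if $p=2$, and let $\ell$ be a prime generating $\Z_p^\times$ topologically otherwise. Then $\M_V(-w)\simeq\Sigma^{-1}\Sph$. For a suitable such equivalence, the connecting map $\partial\colon\Gamma_w(\RR)\to\Gamma_{w+2}(\CC)$ of~\eqref{eq:main} satisfies
\[ \tau^2\partial\simeq(\ell^{-w}-1)\cdot\mathrm{res}, \]
where $\mathrm{res}\colon\Gamma_w(\RR)\to\Gamma_w(\CC)$ is base change.
\end{proposition}

\begin{proof}
Embed the henselization $\OO$ of $\Z_{(\ell)}$ into $\CC$. Following \cite{dwyer-friedlander}, consider the map
\begin{equation}\label{eq:df}
\RG(X,\cF)\longrightarrow\RG(\RR,\cF)\times_{\RG(\CC,\cF)}\RG(\OO,\cF).
\end{equation}
It is an equivalence for $\cF=\Z/p$. For $p=2$, the classes of $-1$ and $2$ in $H^1(X,\Z/2)$ map to a basis of $\RR^\times/2\times\FF_3^\times/2$. In degree $2$, the group $\mathrm{Br}(\Z[1/2])=\Z/2$ is detected over $\RR$, and Lemma~\ref{lem:pt} covers higher degrees. For odd $p$, the group $H^1(X,\Z/p)$ has order $p$ by the Kronecker-Weber theorem and is detected by the Frobenius at $\ell$. The group $H^2(X,\Z/p)$ then vanishes by Tate's Euler characteristic formula.

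The sheaf $\mu_p^{\otimes-w}$ is constant. By d\'evissage and passage to Postnikov limits, \eqref{eq:df} is an equivalence for $\cF=\Sph(-w)\wedge c(T)$ whenever $T$ is bounded below and of finite type. The stalk of this sheaf is $T$, on which the Frobenius at $\ell$ acts by $\ell^{-w}$. So $\RG(\OO,\cF)$ is the fiber of $\ell^{-w}-1$ on $T$. It follows that $\RG_V(X,\cF)\simeq\Sigma^{-1}T$, naturally in $T$. The connecting map $\RG(\RR,\cF)\to T$ is $\ell^{-w}-1$ times the passage to the stalk.

Take $T=\fil^w$. Realizing $\f_w\B^\bullet$ maps~\eqref{eq:main} to the fiber sequence defining $\RG_V(X,\cF)$. By the naturality in Proposition~\ref{prop:constant}, the map on fibers is the desuspension of $\tau^2\colon\fil^{w+2}\to\fil^w$. Comparing connecting maps gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
It remains to identify $\M_V(n)$ in~\eqref{eq:main}, where $n=-w$. Proposition~\ref{prop:boundary} does so for $p=2$. Let $p$ be odd. Then $H^0_V(X,\mu_p^{\otimes n})=0$ and $H^2_V=H^2_\et$. Tate's Euler characteristic formula \cite[Theorem I.5.1]{milne} gives
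\[ \dim H^1_V(X,\mu_p^{\otimes n})=\dim H^2_V(X,\mu_p^{\otimes n})+1=e+1. \]
By Lemma~\ref{lem:moore}, $\M_V(n)$ is the fiber of a map from a sum of $e+1$ spheres of dimension $-1$ to a sum of $e$ such spheres. The matrix of this map has cokernel $H^2_\et(X,\Z_p(n))$. Its Smith normal form yields
\[ \M_V(n)\simeq\Sigma^{-1}\Sph\vee\bigvee_{i=1}^e\Sigma^{-2}\Sph/d_i.\qedhere \]
\end{proof}

For odd $p$, the group $H^2_\et(X,\mu_p^{\otimes n})$ is an eigenspace of $\mathrm{Pic}(\Z[\zeta_p,1/p])/p$, since the Brauer group of that ring is trivial. This gives $e=0$ for regular primes, as claimed in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
No completion is implicit in this proof. By \cite{heller-ormsby} and the tom Dieck splitting,
\[ \Gamma_0(\RR)\simeq\Sph\vee\Sigma^\infty\RR P^\infty_+\simeq\Sph\vee\Sph\vee\Sigma^\infty\RR P^\infty. \]
Together with Theorem~\ref{thm:A}, this shows that the fiber $\Phi$ of $\Gamma_0(\Z)\to\Gamma_0(\RR)$ has finitely generated homotopy groups. Proposition~\ref{prop:boundary} applies to $w=0$ at every prime, so $\Phi^\wedge_p\simeq\Sigma^{-1}(\fil^2)^\wedge_p$. The spectrum $\fil^2$ is $2$-connective, whereas $\gr^0=\Z$ and $\gr^1=\Sigma\Z/2$. Hence $\fil^2\simeq\tau_{\geq2}\Sph$. It follows that $\Phi$ has finite homotopy groups. So it is the product of its completions, and $\Phi\simeq\Sigma^{-1}\tau_{\geq2}\Sph$.

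It remains to show that $\partial\colon\Gamma_0(\RR)\to\tau_{\geq2}\Sph^\wedge_p$ is null for each $p$. On the two sphere summands this is clear. By Proposition~\ref{prop:boundary}, the composite of $\partial$ with the map to $\Sph^\wedge_p$ is null. So $\partial$ factors through $\Sigma^{-1}\tau_{\leq1}\Sph^\wedge_p$, which has no homotopy in positive degrees. Every map from the $1$-connective spectrum $\Sigma^\infty\RR P^\infty$ to it is null.
\end{proof}

At odd primes the real place is not needed. Let $\Sph A$ denote the Moore spectrum of an abelian group $A$.

\begin{corollary}\label{cor:odd}
Let $p$ be odd, and write $H^i=H^i_\et(\Z[1/p],\Z_p(-w))$.
\begin{enumerate}
\item If $w<0$, or if $p-1$ does not divide $w$, then
\[ \Gamma_w(\Z)\simeq\Sigma^w\Sph\vee\bigl(\Sigma^{-1}\Sph H^1\vee\Sigma^{-2}\Sph H^2\bigr)\wedge\Gamma_{w+2}(\CC). \]
\item If $p-1$ divides $w$, then $\Gamma_w(\Z)\simeq\Sigma^w\Sph\vee\Gamma_w(\FF_\ell)$, with $\ell$ as in Proposition~\ref{prop:boundary}.
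\end{enumerate}
\end{corollary}

\begin{proof}
Proposition~\ref{prop:eta} splits off $\Sigma^w\Sph$, with complement $\Phi_w$ for $V=\emptyset$. By the sparseness of the Adams-Novikov $E_2$-term, $\gr^q$ is $p$-adically trivial unless $q$ is a nonnegative multiple of $p-1$. The complex $\Z(1)(\Z)$ is $p$-adically trivial as well.

In case (1), Theorem~\ref{thm:number-rings} therefore gives $\Phi_w\simeq\M_\emptyset(-w)\wedge\fil^{w+2}$. As $w\neq0$, the homology of $\M_\emptyset(-w)$ is concentrated in degrees $-1$ and $-2$. At an odd prime, such a spectrum is the sum of the corresponding Moore spectra.

In case (2), compare the filtrations with layers~\eqref{eq:layer} over $\Z$ and over $\FF_\ell$. They are complete by~\eqref{eq:complete}. Only weights $n=q-w\geq0$ divisible by $p-1$ occur. The map $\Z/p(n)(\Z)\to\Z/p(n)(\FF_\ell)$ is an equivalence for these $n$. This is clear for $n=0$, and follows from Lemma~\ref{lem:bl} and~\eqref{eq:df} for $n\geq2$. Finally, $\unit_{\FF_\ell}/p$ is $\eta$-complete, because $\FF_\ell$ has no orderings.
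\end{proof}

\begin{corollary}\label{cor:integral}
The following hold without completion.
\begin{enumerate}
\item For $n\geq2$, after inverting $2$,
\[ \pi_{s-(n)}\unit_\Z\cong\pi_s^\Top\oplus\pi_{s-n+1}\bigl(\Sph K_{2n-1}(\Z)\bigr)\oplus\pi_{s-n+2}\bigl(\Sph K_{2n-2}(\Z)\bigr). \]
\item The group $\pi_{s+(w)}\unit_\Z$ has rank two for $s=w=0$. It has rank one if $s=0$ and $w\neq0$, or if $(s,w)=(2k,-2k-1)$ with $k\geq1$. In all other cases it is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:A}, both statements can be checked after completion at odd primes. For $w=-n\leq-2$ one has $\fil^{w+2}=\Sph$, and $H^i\cong K_{2n-i}(\Z)\otimes\Z_p$ for $i=1,2$ \cite[Section VI.8]{weibel}. So (1) follows from Corollary~\ref{cor:odd}. With Borel's computation of the ranks of $K_*(\Z)$, it implies (2) for $w\leq-2$. The case $w=0$ is Theorem~\ref{thm:C}. For the other weights, use Proposition~\ref{prop:eta} and Theorem~\ref{thm:number-rings} with $V=\emptyset$, noting that $\fil^q$ and $\gr^q$ have finite homotopy groups for $q\geq1$.
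\end{proof}

\begin{example}
Since $K_{22}(\Z)\cong\Z/691$, the group $\pi_{10-(12)}\unit_\Z$ contains an element of order $691$. More generally, the odd part of $\pi_{n-2-(n)}\unit_\Z$ is that of $\pi_{n-2}^\Top\oplus K_{2n-2}(\Z)$. By \cite{kurihara}, the Kummer-Vandiver conjecture is thus equivalent to the statement that $\pi_{n-2-(n)}\unit_\Z$ and $\pi^\Top_{n-2}$ have the same odd part for all odd $n\geq3$.
\end{example}

\begin{remark}\label{rem:zero}
The fiber in Theorem~\ref{thm:B} is concentrated in stems $s\geq1$. For the first summand this holds because $\fil^{w+2}$ is $(w+2)$-connective. The other summands occur only for odd $p$ and could reach the zeroth stem only for $w\geq-2$. They are absent for $w=-2$, since $K_2(\Z)=\Z/2$. For $w>-2$ they start one stem higher, since $\fil^q$ is $(q+1)$-connective at odd primes when $q\geq1$.

Hence $\unit_\Z\to\unit_\RR$ is an isomorphism in stems $s\leq0$ after completion at any prime. Each $\KMW_n(\RR)$ is the sum of a divisible group and the finitely generated group $\KMW_n(\Z)$ of \cite[Example 2.3]{roendigs}. Morel's theorem over $\RR$ and Theorem~\ref{thm:A} now show that the negative stems of $\unit_\Z$ vanish, and that $\KMW_\star(\Z)\to\pi_{0-(\star)}\unit_\Z$ is an isomorphism. This is R\"ondigs' description of the zeroth stem over $\Z$ \cite[Theorem 5.2]{roendigs}.
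\end{remark}

\end{document}
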